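\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathcal Z}
\newcommand{\N}{\mathcal N}
\newcommand{\Hs}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\triangle}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\title{Generic regularity for Plateau, isoperimetric\\ and min-max hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

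\begin{abstract}
We consider hypersurfaces of constant mean curvature, of any Morse index, which are
minimizing only in some neighbourhood of their singular set. In ambient dimension at most
$10$ we prove that, for the typical boundary, all such solutions of the Plateau problem are
smooth, and that for the typical metric so are all the closed ones. It follows that in
dimensions $9$ and $10$ isoperimetric regions are generically smooth, and so are
one-parameter min-max hypersurfaces in orientable manifolds of positive Ricci curvature.
In higher dimensions the singular set generically has codimension larger than $9$ in the
hypersurface. No assumption is made on the tangent cones or on the structure of the
singular set.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

Let $\M$ be a connected smooth manifold without boundary, of dimension $m+1\ge 8$.
Given a smooth metric $g$, a number $c\in\R$, an open set $U\Subset\M$ and a set $E$ of
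finite perimeter, we put
\[
\A_c(E):=P(E,U)-c\,|E\cap U|.
\]
We say that $E$ \emph{minimizes} $\A_c$ in $U$ if $\A_c(E)\le\A_c(F)$ whenever
$E\sd F\Subset U$. We write $\partial E$ for the support of the perimeter measure.
Further notation is collected in Section \ref{s:notation}.

\begin{definition}\label{d:main}
Let $\Gamma\subset\M$ be a smooth closed submanifold of dimension $m-1$, possibly empty.
A compact set $\Sigma$ is a \emph{$c$-hypersurface with minimizing singularities} and
boundary $\Gamma$ if the following hold.
\begin{itemize}
\item[(i)] Outside a compact singular set $\Sing\Sigma$, disjoint from $\Gamma$, it is a
smooth embedded hypersurface with boundary $\Gamma$, of mean curvature $c$ with respect to
a unit normal field $\nu$.
\item[(ii)] There are an open set $U\supset\Sing\Sigma$, disjoint from $\Gamma$, and a
minimizer $E$ of $\A_c$ in $U$ such that $\Sigma\cap U=\partial E\cap U$ and $\nu$ is the
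outer normal of $E$.
\end{itemize}
\end{definition}

The set $U$ may be arbitrarily thin, so $\Sigma$ may be unstable and of arbitrarily large
index. Let
\[
\kappa_m:=\frac{m-2}{2}-\sqrt{\frac{(m-2)^2}{4}-(m-1)}\ \in(1,2].
\]
We call a singular set \emph{small} if it is $\Hs^s$-null for every $s\ge0$ with
$s>m-8-\kappa_m$. Thus
\begin{center}
\emph{a small singular set is empty if $m+1\le 10$, and has dimension less than $m-9$
otherwise.}
\end{center}
The general bound for the dimension is $m-7$.

Fix a nonempty $\Gamma$ as above and a relatively open set $O\subset\Gamma$ that meets
every component of $\Gamma$. Let $\mathcal B$ be the space of smooth embeddings
$b:\Gamma\to\M$ which agree with the inclusion outside $O$. When $\M$ is closed, let
$\mathcal G$ be the space of smooth metrics on $\M$. Both are Baire spaces in the
$C^\infty$ topology. A property holds for the \emph{typical} element if it holds on a
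residual set. Our main results, proved in Section \ref{s:proofs}, are the following.

\begin{theorem}\label{t:plateau}
Fix $g$ and $c$. For the typical $b\in\mathcal B$, every $c$-hypersurface with minimizing
singularities and boundary $b(\Gamma)$, all of whose components meet the boundary, has
small singular set.
\end{theorem}

\begin{theorem}\label{t:closed}
Let $\M$ be closed.
\begin{itemize}
\item[(i)] Fix $c$. For the typical $g\in\mathcal G$, every closed $c$-hypersurface with
minimizing singularities has small singular set.
\item[(ii)] For the typical $g\in\mathcal G$, almost every $v>0$ has the following property.
If $|E|=v$ and $\partial E$, with its outer normal, is a $c$-hypersurface with minimizing
singularities for some $c\in\R$, then its singular set is small.
\end{itemize}
\end{theorem}

Two classical variational problems have solutions in this class.

\begin{corollary}\label{c:iso}
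Let $\M$ be closed. For the typical $g\in\mathcal G$ and almost every $v\in(0,|\M|)$, every
isoperimetric region of volume $v$ has small singular set. If $m+1\le10$, then for each
fixed $v>0$ the metrics whose isoperimetric regions of volume $v$ are all smooth are open
and dense among the metrics of total volume larger than $v$.
\end{corollary}

The \emph{width} $\mathbf W$ of a closed Riemannian manifold is the infimum of
$\sup_tP(E_t)$ over the $L^1$-continuous paths of sets from $\emptyset$ to $\M$. Suppose
that $\M$ is orientable and $\Ric>0$. By \cite{Pitts,SS,Zhou,RL} there is a minimal
hypersurface $\partial E$ of area $\mathbf W$ whose singular set has dimension at most
$m-7$. We call any such boundary a \emph{min-max hypersurface}.

\begin{corollary}\label{c:minmax}
Let $\M$ be closed and orientable. For the typical metric of positive Ricci curvature,
every min-max hypersurface has small singular set. In particular it is smooth if
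$m+1\le10$.
\end{corollary}

If one asks only for the existence of a smooth minimal hypersurface, then one more
dimension is available. This is shown in Section \ref{s:eleven}.

\begin{theorem}\label{t:eleven}
Let $\M$ be closed and orientable, with $m+1\le 11$. The metrics which admit a smooth,
closed, embedded, two-sided minimal hypersurface contain an open and dense subset of the
metrics of positive Ricci curvature.
\end{theorem}

We do not settle generic regularity of area-minimizers in dimension $12$ or higher. Nor do
we treat arbitrary stable hypersurfaces, since condition (ii) of Definition \ref{d:main} is
essential to our proofs.

\subsection{Content of the paper}

Generic regularity for minimizers rests on the fact that ordered data produce nested
solutions. This fails for unstable solutions and under a volume constraint, where the
response to a one-sided perturbation may change sign on the singular set. For isolated
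singularities one can use a Fredholm theory for the Jacobi operator instead. No such theory
is available in dimensions $9$ and $10$, where the singularities need not be isolated.

We replace it with a nonlinear estimate. After the preliminaries of Section
\ref{s:notation}, we prove in Section \ref{s:stability} a quadratic stability inequality
near an arbitrary singular set. It implies that the singular part of a solution depends in
a Lipschitz way on its trace on a smooth cut $\gamma$. In Section \ref{s:leaves} we show
that almost every leaf of a nested family has small singular set. In Section
\ref{s:proofs} we use Runge approximation to build a finite-dimensional family of
perturbations, whose parameter is a Lipschitz function of a finite-dimensional coordinate
$\xi$ close to the trace on $\gamma$. Along a family of parallel lines in the space of
$\xi$ the solutions are nested near their singular sets, although they may cross elsewhere.
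The theorems then follow from Fubini's theorem, because Lipschitz maps preserve null sets.

\subsection{Previous results on generic regularity}

Our starting point is the work of Caldini, Marchese, Merlo and Steinbr\"uchel \cite{CMMS}.
They prove generic uniqueness for the Plateau problem in every dimension and codimension,
and they recall generic regularity as an open problem. The space $\mathcal B$ is a smooth
version of their space of local perturbations. For smooth solutions of arbitrary index, the
basic generic result is White's bumpy metrics theorem \cite{White}.

For minimizing hypersurfaces, generic smoothness is due to Hardt and Simon \cite{HS} and
Smale \cite{Smale} in dimension $8$, to Chodosh, Mantoulidis and Schulze
\cite{CMS1,CMS2} in dimensions $9$ and $10$, and to Chodosh, Mantoulidis, Schulze and Wang
\cite{CMSW} in dimension $11$. In higher codimension it can fail \cite{Liu}.

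For isoperimetric and min-max hypersurfaces, the results that we know are confined to
dimension $8$. Chodosh, Liokumovich and Spolaor \cite{CLS} treat min-max hypersurfaces in
positive Ricci curvature. Li and Wang \cite{LW} treat all locally stable minimal
hypersurfaces, so in that dimension they obtain more than Theorem \ref{t:closed}(i) for
$c=0$. Constant mean curvature is considered by Bellettini and Marshall-Stevens \cite{BMS},
and isoperimetric regions by Marshall-Stevens and Niu \cite{MSN}. For generic uniqueness of
isoperimetric regions in every dimension see \cite{Niu}.

Several ingredients below are borrowed. Section \ref{s:leaves} adapts the argument of
\cite{CMS1,CMS2} to constant mean curvature; that argument uses \cite{Simon08,Wang} and
parallels \cite{FRS}. The penalization in Section \ref{s:stability} is a form of the
selection principle of Cicalese and Leonardi \cite{CL}. Quadratic stability inequalities
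for smooth solutions and for Lawson cones can be found in \cite{DM,IM}. The modification of
sweepouts in Section \ref{s:proofs} and the conformal changes in Section \ref{s:eleven}
follow ideas of \cite{CLS,Smale}. The new steps are Theorem \ref{t:stability} and
Proposition \ref{p:sard}.

\section{Notation and preliminaries}\label{s:notation}

We refer to \cite{Maggi,SimonBook} for the facts in this paragraph. A set $E$ is a
\emph{$\Lambda$-minimizer} in $U$ if $P(E,U)\le P(F,U)+\Lambda|E\sd F|$ whenever
$E\sd F\Subset U$. Then $\partial E=\Reg E\cup\Sing E$, where $\Reg E$ is a $C^{1,\alpha}$
hypersurface and $\dim\Sing E\le m-7$. For $x\in\partial E$ and small $r$, the ratio
\[
\Theta(E,x,r):=e^{Cr}r^{-m}P(E,B_r(x))
\]
is nondecreasing in $r$ and lies between two positive constants. For smoothly converging
metrics, $\Lambda$-minimizers are compact in $L^1_{\rm loc}$. Their boundaries converge as
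measures, locally in the Hausdorff distance, and in $C^{1,\alpha}$ near regular points of
the limit. The last convergence is smooth if the mean curvatures are constant.

An \emph{entire minimizer} is a nontrivial local minimizer of the perimeter in $\R^{m+1}$.
We use three facts about entire minimizers.
\begin{itemize}
\item[(F1)] $\Reg E$ is connected, and every nonnegative superharmonic function on
$\Reg E$ is integrable on bounded sets. This follows from the indecomposability theorem
and the weak Harnack inequality of \cite{BG}.
\item[(F2)] Two nested entire minimizers whose boundaries meet are equal \cite{Simon87}.
\item[(F3)] Let $E$ be a singular cone. The translations which preserve $E$ form a subspace
of dimension at most $m-7$. On the regular part of the link, the bottom of the Dirichlet
spectrum of $-\Delta-|A|^2$ is at most $-(m-1)$, see \cite{Zhu}.
\end{itemize}
Here $A$ is the second fundamental form. The Jacobi operator is
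$L:=\Delta+|A|^2+\Ric(\nu,\nu)$, and the linearization of the mean curvature is $-L$.

\begin{lemma}\label{l:components}
Let $E$ minimize $\A_c$ in $U$. The components of $\partial E\cap U$ form a locally finite
family, and each of them has connected regular part.
\end{lemma}

\begin{proof}
Since $\Hs^{m-1}(\Sing E)=0$, each component of $\Reg E$ is a varifold of bounded mean
curvature in $U$. By monotonicity it has area at least $r^m/C$ in every small ball of
radius $r$ centred on its closure. This gives local finiteness. Fix $x\in\partial E$ and
apply (F1) to a tangent cone at $x$. Along a sequence $r\to0$, all of
$\partial E\cap B_r(x)$ except for area $o(r^m)$ lies in one component of $\Reg E$. Hence
$x$ belongs to the closure of exactly one component.
\end{proof}

The next lemma is a form of the decay estimates in \cite{Simon08,Wang}.

\begin{lemma}\label{l:jacobi}
Let $E$ be a singular minimizing cone and let $u>0$ solve $Lu=0$ on $\Reg E$. For every
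nonempty compact $K\subset\Reg E$ and every $0<\kappa<\kappa_m$ we have
$r^\kappa\min_{rK}u\to\infty$ as $r\to0$.
\end{lemma}

\begin{proof}
Take $\kappa<k<\kappa_m$, so that $k(m-2-k)<m-1$. By (F3) there is a smooth compact domain
in the regular part of the link whose first Dirichlet eigenvalue is at most $-k(m-2-k)$.
Let $\varphi\ge0$ be the eigenfunction and put $I(r):=\int u(r\theta)\varphi(\theta)\,d\theta$.
Since $u>0$ and the outer derivative of $\varphi$ is nonpositive, integration by parts
gives
\[
r^2I''+(m-1)rI'+k(m-2-k)I\le0.
\]
Thus $J:=r^kI$ satisfies $(r^{m-1-2k}J')'\le0$, where $m-1-2k\ge1$. If $J'$ were positive
somewhere, then $J'\ge 1/(Cr)$ near $0$ and $J$ would become negative. So $J$ is
nonincreasing and $I(r)\ge I(1)r^{-k}$ for $r\le1$. Harnack's inequality on the connected
cone $\Reg E$ gives $\min_{rK}u\ge I(r)/C$.
\end{proof}

A \emph{$\lambda$-pair} $(E,F)$ consists of two nested $\Lambda$-minimizers such that
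$\Reg E$ has constant mean curvature and the weak mean curvature of $\Reg F$ differs from
this constant by at most $\lambda$. For $x\in\partial E$ we define the \emph{median gap}
$\sigma(x,r)$ as the least $d\ge0$ such that $\dist(\cdot,\partial F)\le d$ on at least
half of $\partial E\cap B_r(x)$, in the sense of area.

\begin{lemma}\label{l:pairs}
Let $(E_j,F_j)$ be $\lambda_j$-pairs, with the same $\Lambda$, for smoothly converging
metrics. Assume that $E_j$ and $F_j$ converge to the same set $E$, that $\eps_j\downarrow0$
and that $\lambda_j\le C\eps_j$. Let $w_j\ge0$ be the absolute difference of their heights
as normal graphs over compact subsets of $\Reg E$. Along a subsequence, $w_j/\eps_j$
converges locally uniformly to a function $u:\Reg E\to[0,\infty]$, which on each component
is either finite or identically $\infty$. If $\lambda_j=o(\eps_j)$, then $Lu=0$ where $u$
is finite. Moreover, if $\partial E_j\ni x_j\to x$, then
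\begin{equation}\label{e:median}
\min_Ku\le\liminf_j\frac{\sigma_j(x_j,r)}{\eps_j},\qquad
\limsup_j\frac{\sigma_j(x_j,r)}{\eps_j}\le \frac C{r^{m}}\int_{\Reg E\cap B_{2r}(x)}u
\end{equation}
for every compact $K\subset\Reg E\cap B_r(x)$ carrying more than half of the area of
$\partial E\cap\overline B_r(x)$. The constant depends only on the lower density bound.
\end{lemma}

\begin{proof}
The function $w_j$ solves a linear equation in divergence form with right-hand side
$O(\lambda_j)$. Its coefficients converge in $C^{0,\alpha}_{\rm loc}$ to those of $L$.
The assertions on $u$ follow from Harnack's inequality and elliptic estimates. On compact
regular regions we have $\dist(\cdot,\partial F_j)=(1+o(1))w_j$. Now \eqref{e:median}
follows from the convergence of the areas and from Chebyshev's inequality.
\end{proof}

\section{Minimizers are quadratically stable near the singular set}\label{s:stability}

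In this section we consider sets which satisfy
\begin{equation}\label{e:weak}
\A_c(E)\le\A_c(F)+\Lambda_0|E\sd F|^2\qquad\text{whenever }E\sd F\Subset U.
\end{equation}
They are $\Lambda$-minimizers for some $\Lambda$, and they have mean curvature $c$.
Minimizers satisfy \eqref{e:weak} with $\Lambda_0=0$; the case $\Lambda_0>0$ is needed for
isoperimetric regions. We show that near the singular set the sign of the error term can
be reversed.

\begin{theorem}\label{t:stability}
Let $E_0$ satisfy \eqref{e:weak} for $g_0$ and $c_0$, and let $K\subset\partial E_0\cap U$
be compact with $\Hs^m(K)=0$. There are an open set $W$ with $K\subset W\Subset U$ and a
neighbourhood of $(g_0,c_0,E_0)$ in $C^\infty\times\R\times L^1(U)$ with the following
property. If $(g,c,E)$ lies in this neighbourhood and satisfies \eqref{e:weak} with the
same $\Lambda_0$, then
\begin{equation}\label{e:stab}
\A_c(G)\ge\A_c(E)+|E\sd G|^2\qquad\text{whenever }E\sd G\subset W.
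\end{equation}
\end{theorem}

The main step is to show that the volume between two nested solutions is controlled by
their median gap, and so cannot concentrate on the singular set.

\begin{lemma}\label{l:harnack}
Fix $\Lambda$, an open set $U'\Subset\M$ and a compact family of smooth metrics. There are
$M,\rho>0$ such that every $\lambda$-pair in $U'$, with $\lambda>0$, satisfies
\begin{equation}\label{e:harnack}
|(E\sd F)\cap B_r(x)|\le M r^m\big(\sigma(x,r)+\lambda r\big)
\end{equation}
for all $x\in\partial E\cap U'$ and $0<r\le\rho\min\{1,\dist(x,\partial U')\}$.
\end{lemma}

\begin{proof}
Suppose not, and take $\rho=1/j$. There are $\lambda_j$-pairs for which the least constant
$M_j$ in \eqref{e:harnack} tends to infinity. Each $M_j$ is finite, because
$|B_r|\le Cr^{m+1}$ and $\lambda_j>0$. Choose a ball $B_{r_j}(x_j)$ on which
\eqref{e:harnack} fails with $M_j/2$, and rescale it to $B_1$. In the new units, with
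$\eps_j:=\sigma_j(0,1)+\lambda_j$, we have
\begin{equation}\label{e:extremal}
|(E_j\sd F_j)\cap B_1|\ge M_j\eps_j/2.
\end{equation}
In particular $\eps_j\to0$. Since $r_j\to0$, a subsequence of the sets converges to two
nested entire minimizers. Their boundaries meet, because $\sigma_j(0,1)\to0$. By (F2) they
are the same set $E$.

The rescaled mean curvatures differ by at most $\lambda_jr_j=o(\eps_j)$. By Lemma
\ref{l:pairs} and (F1), $w_j/\eps_j$ converges to a function $u\ge0$, which is finite by
the first inequality in \eqref{e:median}. It solves $Lu=0$, so it is superharmonic. By (F1)
it is locally integrable.

Fix a small $\theta>0$. Cover $\Sing E\cap\overline B_1$ by balls $B_\theta(y_i)$ centred
on this set, whose doubles have bounded overlap. Their number is at most $C\theta^{-m}$.
Choose $y_{i,j}\in\partial E_j$ converging to $y_i$. The balls $B_\theta(y_{i,j})$ are
admissible in the definition of $M_j$. By \eqref{e:median}, the volume of $E_j\sd F_j$ in
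their union is at most
\begin{equation}\label{e:cover}
\sum_iM_j\theta^m\big(\sigma_j(y_{i,j},\theta)+\lambda_j\theta\big)
\le M_j\eps_j\Big(C\int_{\bigcup_iB_{2\theta}(y_i)}u+C\theta+o(1)\Big).
\end{equation}
As $\Hs^m(\Sing E)=0$, we can fix $\theta$ so that this is at most $M_j\eps_j/4$ for large
$j$. The rest of $(E_j\sd F_j)\cap B_1$ lies between two graphs over a compact subset of
$\Reg E$, and has volume $O(\eps_j)$. Since $M_j\to\infty$, this contradicts
\eqref{e:extremal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stability}]
Let $W_j$ be the $1/j$-neighbourhood of $K$. If the theorem is false, there are
$(g_j,c_j,E_j)\to(g_0,c_0,E_0)$ satisfying \eqref{e:weak} and sets $G_j$ which violate
\eqref{e:stab} in $W_j$. Write $\A$ for the $j$-th functional. We have
\[
\A(G\cup E)+\A(G\cap E)\le\A(G)+\A(E),\qquad
|E\sd G|^2\le2|G\setminus E|^2+2|E\setminus G|^2 .
\]
Replacing $G_j$ by $G_j\cup E_j$ or $G_j\cap E_j$, and passing to complements if
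necessary, we may therefore assume that
\[
G_j\supset E_j,\qquad \A(G_j)<\A(E_j)+2v_j^2,\qquad 0<v_j:=|G_j\setminus E_j|\to0.
\]
Fix an open set $U'$ with $K\subset U'\Subset U$. Among the sets $F\supset E_j$ with
$F\setminus E_j\subset U'$, let $F_j$ minimize
\[
\A(F)+\beta\big(p(F)-v_j\big)^2+\beta\, q(F)^2,
\]
where $p(F):=|(F\setminus E_j)\cap W_j|$, $q(F):=|(F\setminus E_j)\setminus W_j|$ and
$\beta:=8+15\Lambda_0$. Write $p,q$ for the values at $F_j$. Comparison with $G_j$ and
\eqref{e:weak} give
\[
\beta\big((p-v_j)^2+q^2\big)\le2v_j^2+\Lambda_0(p+q)^2
\le2v_j^2+3\Lambda_0\big(v_j^2+(p-v_j)^2+q^2\big).
\]
Hence $(p-v_j)^2+q^2\le v_j^2/4$, and so
\begin{equation}\label{e:pq}
|(F_j\setminus E_j)\cap W_j|\ge v_j/2,\qquad|F_j\setminus E_j|\le2v_j .
\end{equation}

Let $F\sd F_j\Subset U'$ and $d:=|F\sd F_j|$. By \eqref{e:weak} we have
$\A(F\cap E_j)\ge\A(E_j)-\Lambda_0d^2$, and therefore
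$\A(F\cup E_j)\le\A(F)+\Lambda_0d^2$. Comparing $F_j$ with $F\cup E_j$ we obtain
\[
\A(F_j)\le\A(F)+\beta v_jd+(\beta+\Lambda_0)d^2 .
\]
It follows that $(E_j,F_j)$ is a $\beta v_j$-pair in $U'$, with $\Lambda$ independent of
$j$. Both sets converge to $E_0$. Apply Lemma \ref{l:pairs} with $\eps_j=v_j$. The limit
$u$ is integrable on $\Reg E_0\cap U'$, by \eqref{e:pq} and Fatou's lemma.

Finally, cover $K$ by balls of a small radius $\theta$ as in \eqref{e:cover}. For large $j$
they cover $W_j$. By \eqref{e:pq}, Lemma \ref{l:harnack} and \eqref{e:median},
\[
\frac12\le CM\Big(\int_{\Reg E_0\cap\{\dist(\cdot,K)<2\theta\}}u+\beta\theta\Big).
\]
The right-hand side tends to $0$ with $\theta$, a contradiction.
\end{proof}

\section{Almost every leaf of a nested family has small singular set}\label{s:leaves}

For minimal hypersurfaces in Euclidean space, the following result is essentially contained
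in \cite{CMS1,CMS2}. We give a complete proof in the form that we need.

\begin{proposition}\label{p:leaves}
Fix $g$, $c$, an open set $\Omega\Subset\M$ and any set $T\subset\R$. Let $(E_t)_{t\in T}$
be an increasing, $L^1$-continuous family of minimizers of $\A_c$ in $\Omega$. Assume that,
for each $t\in T$, every component of $\partial E_t\cap\Omega$ contains a regular point $y$
with
\begin{equation}\label{e:speed}
\liminf_{T\ni t'\to t}\frac{\dist(y,\partial E_{t'})}{|t'-t|}>0.
\end{equation}
Then $\Sing E_t$ is small for every $t\in T$ outside a Lebesgue null set.
\end{proposition}

\begin{proof}
Fix $0<\kappa<\kappa_m$.

\smallskip
\emph{Step 1. For $t\in T$ and $x\in\Sing E_t$ there is $C=C(x,t)$ such that}
\begin{equation}\label{e:holder}
|t'-t|\le C\dist(x,\partial E_{t'})^{1+\kappa}\qquad\text{for all $t'\in T$ near $t$.}
\end{equation}
Let $\sigma(r)$ be the median gap of $(E_t,E_{t'})$ in $B_r(x)$. We claim that there are
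$N\in\mathbb N$ and $\eps,r_0>0$, independent of $t'$, such that
\begin{equation}\label{e:growth}
r\le r_0,\ \ 0<\sigma(r)\le\eps r\quad\Longrightarrow\quad
\sigma(2^{-i}r)\ge2^{i\kappa}\sigma(r)\ \text{ for some }1\le i\le N.
\end{equation}
Otherwise take counterexamples with $N=j$ and $\eps=r_0=1/j$, and rescale $B_r(x)$ to
$B_1$. Along a subsequence $E_t$ converges to a singular cone. By (F2) the sets $E_{t'}$
converge to the same cone. Apply Lemma \ref{l:pairs}, normalizing by the median gap in
$B_1$. By \eqref{e:median} the limit $u$ is finite and nonzero, so it is a positive
solution of $Lu=0$. Again by \eqref{e:median}, there is a compact set $K$ such that
$\min_{2^{-i}K}u\le2^{i\kappa}$ for all $i$. This contradicts Lemma \ref{l:jacobi}.

The same blow-up and (F2) give, after decreasing $r_0$, a number $\eta>0$ such that
\begin{equation}\label{e:macro}
r\le r_0,\ \ \sigma(r)>\eps r\quad\Longrightarrow\quad\dist(x,\partial E_{t'})\ge\eta r.
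\end{equation}

By Lemma \ref{l:components} we may assume that $B_{r_0}(x)$ meets only one component of
$\partial E_t$. Its regular part is connected and contains a point $y$ as in
\eqref{e:speed}. Harnack's inequality and the continuity of the family give
$|t'-t|/C\le\sigma(r_0)\le\eps r_0$ for $t'\ne t$ near $t$. Starting from $r_0$, apply
\eqref{e:growth} repeatedly until a radius $r$ with $\sigma(r)>\eps r$ is reached. The
preceding radius $r'\le2^Nr$ satisfies $\sigma(r_0)(r_0/r')^\kappa\le\eps r'$. Thus
$|t'-t|\le Cr^{1+\kappa}$, and \eqref{e:holder} follows from \eqref{e:macro}.

\smallskip
\emph{Step 2. The set $S:=\bigcup_t\Sing E_t$ has dimension at most $m-7$.}
We work in a compact subset of $\Omega$. Given $\delta>0$, we write $S$ as a countable
union of sets $S'$, each with a radius $r_1\le1$, such that every $x\in S'$ is singular for
some $E_t$ with $\Theta(E_t,x,r_1)\le\Theta(E_t,x,0^+)+\delta$. Fix $\eps>0$. We claim
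that, if $\delta$ is small, then for $x\in S'$ and $r\le\delta r_1$ the set $S'\cap B_r(x)$
lies within distance $\eps r$ of an $(m-7)$-plane, in normal coordinates at $x$.

Indeed, take a sequence of counterexamples with $\delta\to0$ and rescale. The leaves
through the centres converge to a singular minimizing cone $Q$. If $y$ is a limit of
rescaled points of $S'$, their leaves subconverge to $y+Q'$, where $Q'$ is a minimizing
cone. The sets $Q$ and $y+Q'$ are nested. By blowing down, so are $Q$ and $Q'$, and (F2)
gives $Q'=Q$. By scaling, $\tau y+Q$ lies on the same side of $Q$ for all $\tau>0$. Hence
the bounded Jacobi field $y\cdot\nu$ does not change sign. By the strong maximum principle
and Lemma \ref{l:jacobi} it vanishes. So $y$ belongs to the subspace in (F3), which proves
the claim.

Consequently $S'\cap B_r(x)$ is covered by $C\eps^{7-m}$ balls of radius $C\eps r$ centred
on $S'$. By iteration, $\dim S'\le m-7+o(1)$ as $\eps\to0$.

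\smallskip
\emph{Step 3. Conclusion.} Let $s\ge0$ with $s+1+\kappa>m-7$. By Step 1, the set of pairs
$(x,t)$ with $x\in\Sing E_t$ is a countable union of pieces on each of which
$|t-t'|\le C\dist(x,x')^{1+\kappa}$. By Step 2, the projection of a piece to $\Omega$ can
be covered by sets of diameters $d_i$ with $\sum_id_i^{s+1+\kappa}$ arbitrarily small.
The $i$-th set only meets the fibres over an interval of length $Cd_i^{1+\kappa}$. Hence
the upper integral in $t$ of the Hausdorff content $\Hs^s_\infty$ of the fibres is at most
$C\sum_id_i^{s+1+\kappa}$. So $\Hs^s(\Sing E_t)=0$ for almost every $t$. It remains to let
$\kappa\uparrow\kappa_m$ and to use countably many values of $s$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

We treat Theorems \ref{t:plateau} and \ref{t:closed} together. A \emph{datum} $\mathsf d$
is a boundary $b\in\mathcal B$ in the first case and a metric $g\in\mathcal G$ in the
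second.

Fix a complete background metric, a base point and a countable base of the topology of
$\M$. Choose $j\in\mathbb N$, a rational $s\ge0$ with $s>m-8-\kappa_m$, and finite unions
$U'\Subset U\Subset\M$ of basic open sets. Let $\Z$ be the family of all tuples
$z=(\mathsf d,c,\Sigma,\nu,E)$ which satisfy Definition \ref{d:main} with this $U$, together
with the following conditions.
\begin{itemize}
\item $|c|\le j$. The hypersurface $\Sigma$ has area at most $j$ and lies within distance
$j$ of the base point. Its boundary has distance at least $1/j$ from $U$.
\item At scale $1/j$ around each point of $\Sigma\setminus\overline{U'}$, the hypersurface
is a single graph with $C^{2,1}$ norm at most $j$, up to the boundary.
\item Every component of $\Sigma$ meets $\overline{U'}$. In the case of Theorem
\ref{t:plateau}, it also meets the boundary.
\item $\Hs^s_\infty(\Sing\Sigma)\ge1/j$.
\end{itemize}
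In the case of Theorem \ref{t:closed}(ii) we also require that $E$ be defined on all of
$\M$, with $\Sigma=\partial E$.

Every hypersurface under consideration whose singular set is not small belongs to one of
these countably many families. For the third condition, add to $U$ a small ball on each
smooth component; a smooth hypersurface of constant mean curvature is minimizing in small
balls.

We give $\Z$ the topology of convergence of $\mathsf d$ and $c$, Hausdorff convergence of
$\Sigma$, $L^1$ convergence of $E$, and smooth convergence of $(\Sigma,\nu)$ near regular
points of the limit. This topology is separable and metrizable. By the compactness of
minimizers and the Schauder estimates, the projection $z\mapsto\mathsf d$ is proper. Note
that the last condition passes to the limit, because the singular sets eventually lie in
any neighbourhood of the singular set of the limit.

\begin{proposition}\label{p:sard}
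Every $z_0\in\Z$ has a closed neighbourhood $\N$ with the following property. Given the
datum $\mathsf d$ of any element of $\N$, there is a continuous family of data
$\mathsf d_a$, indexed by a closed ball $\mathbf B\subset\R^k$ and equal to $\mathsf d$ at
its centre, such that:
\begin{itemize}
\item[(i)] for each $c$, the set of $a\in\mathbf B$ for which some element of $\N$ has
datum $\mathsf d_a$ and mean curvature $c$ is null in $\R^k$;
\item[(ii)] in the case of Theorem \ref{t:closed}(ii), the set of pairs $(a,|E|)$ arising
from elements of $\N$ with datum $\mathsf d_a$ is null in $\R^{k+1}$.
\end{itemize}
\end{proposition}

\begin{proof}
We denote the objects attached to $z_0$ by a subscript $0$. Let $\Gamma_0$ be the boundary
of $\Sigma_0$ and let $L$ be its Jacobi operator.

\smallskip
\emph{Step 1. Cutting off the singular set.}
Let $K$ be the union of $\Sing\Sigma_0$ and of one point of $\overline{U'}$ in each
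component of $\Sigma_0$. Let $W$ be given by Theorem \ref{t:stability}. We shrink $W$ so
that $\Sigma_0\cap\overline W$ has small area. Then, by monotonicity, no hypersurface in a
small $\N$ has a closed component inside $W$.

By Lemma \ref{l:components} there is a smooth compact domain $D\subset\Sigma_0\setminus K$,
with $\Sigma_0\setminus D\Subset W$, which meets each component of $\Sigma_0$ in a nonempty
connected set. Write $\partial D=\Gamma_0\cup\gamma$. Each component of $D$ meets $\gamma$.
Choose an open set $\Omega\Subset W$ with $\Omega\cap\Sigma_0=\Sigma_0\setminus D$ and
$\partial\Omega\cap\Sigma_0=\gamma$, whose boundary near $\gamma$ consists of geodesic
segments normal to $\Sigma_0$.

Let $R_\tau\subset\overline{\Sigma_0\setminus D}$ be the closed collar of $\gamma$ of width
$\tau$, and put $D_\tau:=D\cup R_\tau$. We fix a small $\tau$ such that $R_{3\tau}$ is a
smooth collar and $L$ has no Dirichlet kernel on $R_\tau$ or on $D_\tau$. This is possible
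by strict domain monotonicity of the eigenvalues.

\smallskip
\emph{Step 2. The perturbations.}
We define a vector space $\mathcal V$ and perturbed data $\mathsf d_h$, for
$h\in\mathcal V$.

For metrics, $\mathcal V$ consists of the smooth functions which vanish on $\Sigma_0$ and
near $\overline\Omega$, and $g_h:=e^{2h}g$. At $g_0$, the derivative of the mean curvature
of $\Sigma_0$ in the direction $h$ is $f_h=m\,\partial_\nu h$. This can be any element of
$C_c^\infty(\operatorname{int}D)$.

For boundaries, $\mathcal V$ consists of the smooth vector fields with compact support
disjoint from $\overline U\cup(\Gamma\setminus O)$. Let $\Psi_h$ be the time-one flow of
$h$. For $b$ near $b_0$, choose a diffeomorphism $\Phi$ near the identity, equal to the
identity near $\overline U$, with $\Phi\circ b_0=b$. Put
$b_h:=\Phi\circ\Psi_h\circ b_0\in\mathcal B$. We pull back the metric and the
hypersurfaces by $\Phi\circ\Psi_h$. Then the boundary is always $\Gamma_0$ and, as in the
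first case, only the metric varies. Now $f_h=-L(h\cdot\nu)$.

In both cases the metric near $\overline\Omega$ does not depend on $h$. Let $p_h$ solve
$Lp_h=f_h$ in $D_\tau$, with $p_h=0$ on $\partial D_\tau$. We claim that
\begin{equation}\label{e:runge}
\{p_h|_\gamma:h\in\mathcal V\}\text{ is dense in }C^2(\gamma).
\end{equation}
Let $\mu\in C^2(\gamma)^*$ annihilate this space. Apply $\mu$ to one variable of the
Dirichlet Green function of $L$ on $D_\tau$. We obtain a function $\psi$ on
$D\setminus\gamma$ with $L\psi=0$, which vanishes on $\Gamma_0$ and satisfies
$\int\psi f_h=0$ for all $h$. For metrics it follows at once that $\psi=0$. For boundaries,
Green's formula shows that the conormal derivative of $\psi$ vanishes on $b_0(O)$. This set
meets every component of $D$, so $\psi=0$ by unique continuation.

Now take $\phi\in C^\infty(\gamma)$. Solve $Lq=0$ in $R_\tau$, with $q=\phi$ on $\gamma$
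and $q=0$ on the rest of $\partial R_\tau$. Extend $q$ smoothly to $D_\tau$, so that it
vanishes near $\Gamma_0$. Then $Lq$ is supported in $D$ and vanishes to infinite order on
$\gamma$. It is therefore a smooth limit of functions in $C_c^\infty(\operatorname{int}D)$.
Since $\psi=0$, we get $\mu(\phi)=0$. This proves \eqref{e:runge}.

\smallskip
\emph{Step 3. The trace on $\gamma$ controls the singular part.}
Let $z,z'$ be close to $z_0$, with the same metric near $\overline\Omega$. Their
hypersurfaces are normal graphs of small functions $u,u'$ over $D_{3\tau}$, which vanish on
$\Gamma_0$. Put
\[
w:=u'-u,\qquad\delta:=\|w\|_{C^2(\gamma)}+|c'-c|,\qquad X:=|(E\sd E')\cap\Omega|.
\]
We claim that
\begin{equation}\label{e:lipschitz}
X+\|w\|_{C^1(R_\tau)}\le C\delta,
\end{equation}
where $C$ depends only on the choices made in Step 1.

On $R_{3\tau}$ the function $w$ solves a linear elliptic equation with right-hand side
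$c-c'$. Estimates up to $\gamma$ give
\begin{equation}\label{e:collar}
\|w\|_{C^1(R_\tau)}\le C\big(\|w\|_{L^1(R_{2\tau})}+\delta\big)\le C(X+\delta).
\end{equation}
Extend $w|_\gamma$ to a function $\widetilde w$ on $R_\tau$ which vanishes near the other
boundary of the collar, with $\|\widetilde w\|_{C^1}\le C\delta$. Let $G$ be equal to $E$
outside $\Omega$, and inside $\Omega$ to the set obtained from $E'$ by replacing the graph
of $u'$ with that of $u'-\widetilde w$. Define $G'$ symmetrically, with $u+\widetilde w$.
The traces match on $\partial\Omega$.

Consider the sum $[\A_c(G)-\A_c(E)]+[\A_c(G')-\A_c(E')]$. Only the graphs over $R_\tau$
contribute to it. There the functional has a smooth integrand, and the linear terms cancel
because $(u'-\widetilde w)+(u+\widetilde w)=u+u'$. Hence the sum is at most
$C\delta(\delta+\|w\|_{C^1(R_\tau)})$. The first bracket is at least $|E\sd G|^2$, by
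\eqref{e:stab}. The second is at least $-|c'-c|\,|E'\sd G'|$, because $E'$ minimizes
$\A_{c'}$. Both symmetric differences have volume $X+O(\delta)$. With \eqref{e:collar} we
obtain $X^2\le C\delta(X+\delta)$, and \eqref{e:lipschitz} follows.

We also observe that
\begin{equation}\label{e:order}
c=c'\ \text{ and }\ w>0\text{ on }\gamma\quad\Longrightarrow\quad
E\cap\Omega\subset E'\cap\Omega .
\end{equation}
Indeed, in this case $Y:=(E\setminus E')\cap\Omega$ is compactly contained in $\Omega$.
Submodularity of the perimeter gives
$[\A_c(E\setminus Y)-\A_c(E)]+[\A_c(E'\cup Y)-\A_c(E')]\le0$, so $|Y|=0$ by
\eqref{e:stab}.

\smallskip
\emph{Step 4. A Lipschitz coordinate.}
Let $V$ be a finite-dimensional subspace of the space in \eqref{e:runge}, with the norm
$\|\cdot\|$ of $C^2(\gamma)$. Choose a linear map $a\mapsto h(a)$ from $V$ to $\mathcal V$
with $p_{h(a)}|_\gamma=a$, and put $\mathsf d_a:=\mathsf d_{h(a)}$. Let $\mathbf B\subset V$
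be a small ball centred at $0$, and let $z,z'\in\N$ have data $\mathsf d_a,\mathsf d_{a'}$
with $a,a'\in\mathbf B$. Subtracting the two mean curvature equations, we find that
$\zeta:=w-p_{h(a'-a)}$ solves
\[
\widetilde L\zeta=c-c'+e\quad\text{in }D_\tau,\qquad
\|e\|_{C^2(D_\tau)}\le o(1)\|a'-a\|.
\]
Here $o(1)\to0$ and $\widetilde L\to L$ smoothly, as $\N$ and $\mathbf B$ shrink with $V$
fixed. On $\partial D_\tau$ we have $|\zeta|=|w|\le C\delta$, by \eqref{e:lipschitz}.
Since $L$ has no Dirichlet kernel on $D_\tau$, for small $\N$ and $\mathbf B$ we get
\begin{equation}\label{e:outer}
\|\zeta\|_{C^0(D_\tau)}+\|\zeta\|_{C^3(\gamma)}\le C_0\delta+\tfrac12\|a'-a\|,
\end{equation}
where \emph{$C_0$ does not depend on $V$}. On $\gamma$ we have $\zeta=w-(a'-a)$. Hence
\begin{equation}\label{e:gain}
\|a'-a\|\le2(C_0+1)\delta,\qquad\|\zeta\|_{C^3(\gamma)}\le(2C_0+1)\delta .
\end{equation}

We now choose $V$. Let $\eps:=1/(10(2C_0+1))$. The inclusion $C^3(\gamma)\to C^2(\gamma)$
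is a norm limit of operators of finite rank. By \eqref{e:runge} there are a space $V$ as
above and a linear map $\Pi:C^3(\gamma)\to V$ with
\[
\|\phi-\Pi\phi\|\le\eps\|\phi\|_{C^3(\gamma)}\qquad\text{for all }\phi\in C^3(\gamma).
\]
Put $k:=\dim V$, and fix a closed $\N$ and a closed $\mathbf B$ for which \eqref{e:outer}
holds. Let $Z$ be the set of pairs $(a,z)\in\mathbf B\times\N$ such that $z$ has datum
$\mathsf d_a$. It is compact. On $Z$ we define the continuous map
\[
\xi:=a+\Pi(u|_\gamma-a)\in V .
\]
For two elements of $Z$ we have $w-(\xi'-\xi)=\zeta-\Pi\zeta$ on $\gamma$. By
\eqref{e:gain},
\begin{equation}\label{e:xi}
\|w-(\xi'-\xi)\|\le\frac\delta{10},\qquad\text{and therefore}\qquad
\delta\le\frac{10}9\big(\|\xi'-\xi\|+|c'-c|\big).
\end{equation}
By \eqref{e:gain} and \eqref{e:xi}, the parameter $a$ is a Lipschitz function of $(\xi,c)$
on the compact set $\widehat Z:=(\xi,c)(Z)\subset V\times\R$. In case (ii) the same holds
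for $|E|$. Indeed the two volumes differ by at most $C(X+\|w\|_{C^0(D)}+\|a'-a\|)$, which
is $O(\delta)$ by \eqref{e:lipschitz}, \eqref{e:outer} and \eqref{e:gain}.

\smallskip
\emph{Step 5. Conclusion.}
Let $\omega:=\Pi1$, so that $\|\omega-1\|\le1/10$. Fix $(\xi_*,c)\in V\times\R$ and put
$T:=\{t:(\xi_*+t\omega,c)\in\widehat Z\}$. For each $t\in T$ choose a corresponding element
of $Z$, with set $E_t$. For $t<t'$ in $T$, \eqref{e:xi} gives
\[
\delta\le\frac{11}{9}(t'-t),\qquad
w\ge\Big(\frac9{10}-\frac{11}{90}\Big)(t'-t)\ge\frac{t'-t}2\quad\text{on }\gamma .
\]
The sets $E_t$ minimize $\A_c$ in $\Omega$ for one and the same metric. They are increasing
in $\Omega$ by \eqref{e:order}, and $L^1$-continuous by \eqref{e:lipschitz}. The $C^1$
bound in \eqref{e:lipschitz} shows that $w\ge(t'-t)/4$ on a fixed thinner collar of
$\gamma$. By Step 1, every component of $\partial E_t\cap\Omega$ contains a point over this
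collar, so \eqref{e:speed} holds.

By the definition of $\Z$, none of the sets $\Sing E_t\subset\Omega$ is small. Proposition
\ref{p:leaves} implies that $T$ is null. By Fubini's theorem, every slice of $\widehat Z$
with $c$ fixed is null in $V$, and $\widehat Z$ is null in $V\times\R$. The sets in (i) and
(ii) are Lipschitz images of these sets in spaces of the same dimension, so they are null.
\end{proof}

\subsection{Proof of Theorems \ref{t:plateau} and \ref{t:closed}}

Each family $\Z$ is covered by countably many of the neighbourhoods $\N$ of Proposition
\ref{p:sard}. Fix one of them. For fixed $c$, the data of the elements of $\N$ with mean
curvature $c$ form a closed set, because the projection is proper. This set has empty
interior by Proposition \ref{p:sard}(i). This proves Theorem \ref{t:plateau} and Theorem
\ref{t:closed}(i).

For Theorem \ref{t:closed}(ii), let $I(g)$ be the compact set of volumes $|E|$ of the
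elements of $\N$ with metric $g$. By properness, the Lebesgue measure of $I(g)$ is upper
semicontinuous in $g$. So, for each $i\in\mathbb N$, the metrics for which it is at least
$1/i$ form a closed set. This set has empty interior, by Proposition \ref{p:sard}(ii) and
Fubini's theorem. We conclude by taking the union over $i$, $\N$ and $\Z$. \qed

\subsection{Proof of Corollary \ref{c:iso}}

An isoperimetric region $E$ is a $\Lambda$-minimizer, and $\Reg E$ has constant mean
curvature $c$. Take a vector field which is supported in a small ball around a regular
point and has nonzero flux through $\partial E$. For every small $d\in\R$, its flow can be
used to change the volume by $-d$, and the perimeter then changes by $-cd+O(d^2)$.

Let $U$ be a neighbourhood of $\Sing E$ of small volume, disjoint from that ball. If
$E\sd F\Subset U$, we restore the volume of $F$ in this way, with $d=|F|-|E|$. This gives
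\eqref{e:weak}. By Theorem \ref{t:stability}, $E$ minimizes $\A_c$ in a smaller
neighbourhood of $\Sing E$. Thus $\partial E$ has minimizing singularities, and the first
assertion follows from Theorem \ref{t:closed}(ii).

Now let $m+1\le10$ and fix $v$. Isoperimetric regions for converging metrics are
$\Lambda$-minimizers with a uniform $\Lambda$, and they subconverge to isoperimetric
regions. Hence the metrics which admit a singular isoperimetric region of volume $v$ form a
closed set. Let $g$ be an interior point of this set. The set also contains $\lambda^2g$
for all $\lambda$ near $1$. By scaling, $g$ has singular isoperimetric regions for a whole
interval of volumes. By the first assertion such metrics form a meagre set, so the interior
is empty. \qed

\subsection{Proof of Corollary \ref{c:minmax}}

By Theorem \ref{t:closed}(i) it suffices to prove the following lemma.

\begin{lemma}\label{l:minmax}
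If $\Ric>0$, every min-max hypersurface $\partial E$ has minimizing singularities.
\end{lemma}

\begin{proof}
Let $E_t$ be the sublevel sets of the signed distance from $\partial E$, with $E_0=E$.
They form an $L^1$-continuous path from $\emptyset$ to $\M$. Nearest points on $\partial E$
are regular, and the Heintze--Karcher inequality gives
$\sup_{|t|\ge t_0}P(E_t)<P(E)=\mathbf W$ for every $t_0>0$, see \cite[Section 3]{Zhou}.

Cutting off the constant function $1$ near the singular set, we find a nonnegative
$\varphi\in C_c^\infty(\Reg E)$ with $\int\varphi L\varphi>0$. Extend $\varphi\nu$ along
the normal geodesics to a vector field supported away from $\Sing E$, and let $\Phi_\tau$
be its flow. The function
\[
f(t,\tau):=P(\Phi_\tau(E_t))-P(E_t)
\]
is smooth near the origin, with $f(t,0)=0$ and $\partial_\tau^2f(0,0)<0$. Since $\Ric>0$,
the mean curvature of $\partial E_t$ has the sign of $-t$. So
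$t\,\partial_\tau f(t,0)\le0$, and $f(t,\tau)\le-\tau^2/C$ for small $t,\tau$ with
$t\tau\ge0$.

Fix a small $\tau_0>0$. Starting from $\Phi_{\tau_0}(E)$, increase $t$ from $0$ to
$\tau_0$, then decrease $\tau$ to $0$, and then increase $t$ again. This joins
$\Phi_{\tau_0}(E)$ to $\M$ through sets of perimeter at most $\mathbf W-2\eta$, for some
$\eta>0$. In the same way we join $\Phi_{-\tau_0}(E)$ to $\emptyset$.

Fix a Morse function $\ell$ on $\M$. Its level sets have area at most $Cr^m$ in every ball
of radius $r$, and $\Hs^m(\Sing E)=0$. Hence there is a neighbourhood $U$ of $\Sing E$, on
which $\Phi_\tau$ is the identity, such that
\[
P(E,U)+\sup_\lambda\Hs^m(\{\ell=\lambda\}\cap U)<\eta .
\]
Suppose that $E\sd F\Subset U$ and $P(F)<P(E)$. We join $\Phi_{\pm\tau_0}(E)$ to
$\Phi_{\pm\tau_0}(F)$ by replacing $E$ with $F$ in $U\cap\{\ell<\lambda\}$ and letting
$\lambda$ increase. The perimeter stays below $\mathbf W-\eta$. Moreover, for
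$|\tau|\le\tau_0$,
\[
P(\Phi_\tau(F))=P(F)+f(0,\tau)\le P(F)<\mathbf W .
\]
Concatenating these paths contradicts the definition of $\mathbf W$.
\end{proof}

\section{Smooth minimal hypersurfaces in dimension eleven}\label{s:eleven}

We use the following result of \cite{Smale,CMS1,CMSW}. Given a closed oriented Riemannian
manifold of dimension $m+1\le11$ and a nonzero integral homology class of dimension $m$,
there are arbitrarily small smooth perturbations of the metric for which the class contains
a minimizer with smooth support.

\begin{proof}[Proof of Theorem \ref{t:eleven}]
Let $g$ have positive Ricci curvature and let $\Sigma=\partial E$ be a min-max
hypersurface. By Lemma \ref{l:minmax} and Theorem \ref{t:stability}, inequality
\eqref{e:stab} holds with $c=0$ in a neighbourhood $W$ of $\Sing\Sigma$. We first make
$\Sigma$ the unique minimizer of an auxiliary problem.

Choose $\theta,\psi\in C_c^\infty(\Reg E,[0,1])$ with $\theta=1$ near $\Sigma\setminus W$
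and $\psi=1$ near $\operatorname{supp}\theta$. Put $\chi:=1-\theta^2$, so that
$|\nabla\chi|^2\le C(1-\chi)$. Let $Y$ be a thin neighbourhood of $\Sigma$ with smooth
boundary. In Fermi coordinates $(y,t)$ over $\operatorname{supp}\psi$, define
\[
\Phi(y,t):=(y,\chi(y)t),\qquad f(y,t):=1+\beta\psi(y)t^2 .
\]
Extend $\Phi$ by the identity and $f$ by $1$ to the rest of $\overline Y$. Consider an
$m$-plane whose angle with the level set of $t$ has sine $\alpha$. Since $\Sigma$ is
minimal, the Jacobian $J$ of $\Phi$ on this plane satisfies
\[
J^2\le1-\tfrac12(1-\chi)\alpha^2+C\alpha|t||\nabla\chi|+Ct^2\le1+C't^2 .
\]
Outside the region over $\operatorname{supp}\theta$ we have $J=1$. So for large $\beta$ we
have $J\le f$, with strict inequality where $\psi t\ne0$.

Let $E\sd F\subset\overline Y$. The current $\Phi_\sharp\partial F$ differs from $\Sigma$ by
the boundary of an integral current supported in $W$. Decomposing into level sets and using
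\eqref{e:stab}, we get $\int_{\partial F}f\ge\int_{\partial F}J\ge P(E)$. If equality
holds throughout, then $F=E$ over $\{\psi>0\}$. In that case $E\sd F\subset W$, and $F=E$
by \eqref{e:stab}.

Now give the double of $\overline Y$ a metric $\widetilde g$ which equals $f^{2/m}g$ near
$\Sigma$ and is at least $f^{2/m}g$ on $Y$. We take it to be a large multiple of a fixed
metric outside a compact subset of $Y$. By monotonicity, every minimizer in the nonzero
class $[\Sigma]$ is then supported in $Y$. By folding the double, it is homologous to
$\Sigma$ in $\overline Y$. The decomposition into level sets and the previous paragraph
show that it equals $\Sigma$.

The quoted result gives metrics $\widetilde g_i\to\widetilde g$ with smooth minimizers
$\Sigma_i$. By uniqueness they converge to $\Sigma$, smoothly near its regular points. Near
$\Sigma$ put $g_i:=f^{-2/m}\widetilde g_i$, and extend $g_i$ to $\M$ so that $g_i\to g$.
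Since $f=1$ near $\Sing\Sigma$, the $g_i$-mean curvature $H_i$ of $\Sigma_i$ is supported
over $\operatorname{supp}\psi$, and it tends to $0$ smoothly. Choose functions $h_i\to0$
which vanish on $\Sigma_i$ and satisfy $m\,\partial_\nu h_i=-H_i$ there. Then $\Sigma_i$ is
minimal for the metrics $e^{2h_i}g_i$, which converge to $g$.

Finally, multiply this metric near $\Sigma_i$ by $\exp(\eps\dist(\cdot,\Sigma_i)^2)$. This
keeps $\Sigma_i$ minimal and shifts the spectrum of its Jacobi operator. For small
$\eps>0$ the hypersurface is nondegenerate, and by the implicit function theorem it
persists for all nearby metrics.
\end{proof}

\end{document}
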